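\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CO}{\mathcal O}\newcommand{\CF}{\mathcal F}\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}\newcommand{\CT}{\mathcal T}\newcommand{\CA}{\mathcal A}
\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}
\newcommand{\loc}{\mathrm{loc}}\newcommand{\naive}{\mathrm{naive}}\newcommand{\spin}{\mathrm{spin}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\St}{\mathrm{St}}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\ep}{\epsilon}\newcommand{\ov}{\overline}
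\newcommand{\tw}{\mathbin{\widetilde\times}}
\newcommand{\bw}{{\textstyle\bigwedge}}

\begin{document}
\title[Ramified unitary local models of arbitrary signature]{On Smithling's conjecture and the moduli description of ramified unitary local models of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide Smithling's flatness conjecture for ramified unitary local models in every signature, at every parahoric level and for every odd residue characteristic. For signature $(r,s)$ with $r\ge s$ and index set $I$, the strengthened spin model is flat exactly when $s\le1$, or $r-s\le2$, or $I\subset\{0,1,2\}$. We also find the equations that are missing in the other cases: the local model is always cut out by the spin condition together with an explicit analogue of the wedge condition in a Clifford algebra.
\end{abstract}
\maketitle
\tableofcontents

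\section{Introduction}

\subsection{Background}
Local models are projective schemes, built from linear algebra, which have the same singularities as integral models of Shimura varieties with parahoric level. For PEL data, Rapoport and Zink \cite{RZ} wrote down a moduli problem for them, and Pappas \cite{Pa00} found that it need not be flat when the group is a ramified unitary group. The closure of the generic fiber agrees with the model of Pappas and Zhu \cite{PZ} and has good geometry, but it comes without a functor of points. One therefore looks for conditions on the Hodge filtration which cut it out.

\subsection{Ramified unitary local models}
Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, $p\neq2$. Fix $n=r+s\ge3$ with $r\ge s$, and put $m=\lfloor n/2\rfloor$. A nonempty subset $I\subset\{0,\dots,m\}$ determines a self-dual lattice chain in the split hermitian space of dimension $n$, and closed immersions
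\[
M_I^\loc\subset M_I\subset M_I^\spin\subset M_I^\wedge\subset M_I^\naive
\]
of schemes with a common generic fiber. From right to left, these are the Rapoport--Zink model, the wedge model of Pappas \cite{Pa00}, the spin model of Pappas and Rapoport \cite{PR09}, the strengthened spin model of Smithling \cite{Sm15}, and the flat closure.

Smithling proved that $M_I^\spin$ is topologically flat \cite{Sm11,Sm14} but not always flat, and conjectured that $M_I=M_I^\loc$ in general \cite{Sm15}. After the special cases treated in \cite{Pa00,Sm15,RSZ,Yu}, Luo \cite{Lu24} proved the conjecture for $s=1$ and all $I$. More recently, Luo \cite{Lu26} proved Pappas's conjecture $M^\wedge_{\{0\}}=M^\loc_{\{0\}}$ for $r>s$ and $p\ge2s-1$. Our main result gives the exact range in which Smithling's conjecture holds.

\begin{theorem}\label{main}
The strengthened spin model $M_I(r,s)$ is flat if and only if at least one of the following holds:
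\[
\text{\upshape(i) }s\le1;\qquad\text{\upshape(ii) }r-s\le2;\qquad\text{\upshape(iii) }I\subset\{0,1,2\}.
\]
\end{theorem}

So the conjecture is true for $n\le6$ and first fails in signature $(5,2)$. In every signature outside (i) and (ii), it fails at Iwahori level. Case (i) is Luo's theorem, of which we obtain a different proof.

The failure is repaired by one explicit condition. For $\kappa\in I$, the lattice $\Lambda_\kappa$ carries an integral symmetric form and an operator $\Pi$, given by a uniformizer $\pi$ of $F$. We say that $\CF_\kappa\subset\Lambda_{\kappa,R}$ satisfies the \emph{Clifford condition} if, in the Clifford algebra of $\Lambda_{\kappa,R}$,
\begin{equation}\label{cliff}
v_0v_1\cdots v_s\cdot f_1\cdots f_n=0\qquad\text{for all }v_i\in(\Pi-\pi)\Lambda_{\kappa,R},\ f_j\in\CF_\kappa .
\end{equation}

\begin{theorem}\label{main2}
For every $(r,s)$ and $I$, the local model $M_I^\loc$ over $\CO_F$ is the closed subscheme of $M_I^\naive$ defined by the spin condition and by \eqref{cliff} for all $\kappa\in I$.
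\end{theorem}

Both theorems extend to arbitrary hermitian spaces and to Shimura varieties; see \S\ref{s:app}.

\subsection{The case of a vertex lattice}
We reduce to $I=\{\kappa\}$ by the method of G\"ortz \cite{Go}, as is done in \cite{Lu24}. We then show that the special fiber of the local model is a \emph{linear} section of the naive model in the Pl\"ucker embedding (Proposition \ref{linear}). Flatness thus becomes an upper bound for the dimension of a space of solutions of linear equations. By Howe duality \cite{Ho}, these equations can be written in terms of the group $\Sp_4\times\SL_2\times\SL_2$, whatever the value of $n$. A good filtration then reduces the bound to a count of binary forms with prescribed zeros at three points, which does not depend on $p$.

\subsection{Moduli descriptions}
The table lists axioms from \S\ref{s:mod} which suffice to define $M_I^\loc$.
\begin{center}\small
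\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}\hline
Case&Axioms&Reference\\\hline
$I=\{0\}$&LM1--LM6&Remark \ref{pappas}; cf.\ \cite{Pa00,Lu26}\\\hline
$r-s\le2$&LM1--LM5, LM7&Proposition \ref{balanced}\\\hline
$s\le1$&LM1--LM5, LM8&\cite{Lu24}\\\hline
$I\subset\{0,1,2\}$&LM1--LM8&Theorem \ref{main}\\\hline
arbitrary&LM1--LM5, LM7, LM9&Theorem \ref{main2}\\\hline
\end{tabular}
\end{center}

\subsection{The structure of the paper}
Section \ref{s:mod} defines the moduli problems. Section \ref{s:eq} turns their axioms into linear equations, and Section \ref{s:flat} counts the solutions, which proves all flatness assertions. Section \ref{s:fail} constructs the counterexamples, and Section \ref{s:app} gives applications. The proof of Proposition \ref{linear} is independent of Sections \ref{s:eq}--\ref{s:app} and is postponed to Section \ref{s:lin}.

\section{The moduli problems}\label{s:mod}

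\subsection{Basic setup}
Our assertions descend along unramified extensions, so we pass to the completed maximal unramified extension and assume that the residue field $k$ is algebraically closed. All models are taken over $\CO=\CO_F$. Choose $\pi$ with $\pi^2=\pi_0\in F_0$. The definitions below make sense for all $r,s\ge0$.

Give $F^n$ the hermitian form $\phi(ae_i,be_j)=\bar ab\,\delta_{i,n+1-j}$. Write $\phi=(\,,)+\pi\langle\,,\rangle$ with $F_0$-valued forms, the first symmetric and the second alternating. For $0\le i<n$, let $\Lambda_i$ be the $\CO_F$-span of $\pi^{-1}e_1,\dots,\pi^{-1}e_i,e_{i+1},\dots,e_n$, and set $\Lambda_{i+n}=\pi^{-1}\Lambda_i$. For an $\CO$-algebra $R$ put $\Lambda_{i,R}=\Lambda_i\otimes_{\CO_{F_0}}R$. On it, $\Pi$ denotes $\pi\otimes1$ and $\pi$ denotes the scalar $1\otimes\pi$.

Let $V=F^n\otimes_{F_0}F=V_\pi\oplus V_{-\pi}$ be the eigenspace decomposition for $\Pi$. Put
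\[
W=\bw^nV,\qquad W^{r,s}=\bw^sV_\pi\otimes\bw^rV_{-\pi}\subset W.
\]
The star operator $*$ of the symmetric form, normalized to be an involution, preserves each $W^{r,s}$. Its eigenspaces $W_{\pm1}$ are spanned by the lines of the two families of Lagrangians, and we label them so that $\bw^nV_{-\pi}\subset W_1$. Put
\[
N_s=W^{r,s}\cap W_{(-1)^s},\qquad N_s^-=W^{r,s}\cap W_{(-1)^{s+1}}.
\]
For a subspace $U\subset W$, let $U(\Lambda)=U\cap\bw^n\Lambda_\CO$. This is a direct summand of $\bw^n\Lambda_\CO$. When $\Lambda$ is understood we write $\ov U=U(\Lambda)\otimes k$.

\subsection{The axioms}
An $R$-point of $M_I^\naive$ is a family $(\CF_i\subset\Lambda_{i,R})_{i\in\pm I+n\mathbb Z}$ such that:
\begin{itemize}
\item[LM1.] $\CF_i$ is a $\Pi$-stable direct summand of rank $n$;
\item[LM2.] $\CF_i$ maps into $\CF_j$ for $i<j$;
\item[LM3.] the isomorphism $\pi\otimes1:\Lambda_{i,R}\to\Lambda_{i-n,R}$ takes $\CF_i$ onto $\CF_{i-n}$;
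\item[LM4.] $\CF_{-i}=\CF_i^\perp$ for $\langle\,,\rangle$;
\item[LM5.] $\Pi|\CF_i$ has characteristic polynomial $(T-\pi)^s(T+\pi)^r$.
\end{itemize}
The schemes $M_I^\wedge$, $M_I^\spin$ and $M_I$ are obtained by adding, one after the other:
\begin{itemize}
\item[LM6.] (wedge) if $r\ne s$, then $\bw^{s+1}(\Pi+\pi|\CF_i)=0$ and $\bw^{r+1}(\Pi-\pi|\CF_i)=0$;
\item[LM7.] (spin) $\bw^n\CF_i\subset W_{(-1)^s}(\Lambda_i)\otimes R$;
\item[LM8.] (strengthened spin) $\bw^n\CF_i\subset N_s(\Lambda_i)\otimes R$.
\end{itemize}
It is enough to check LM7 and LM8 for $i\in I$. Indeed, $\bw^n\Pi$ is a scalar on each $W^{r,s}$, and a multiple of $*$ carries $W(\Lambda_i)$ to $W(\Lambda_{n-i})$ and $\bw^n\CF_i$ to $\bw^n\CF_{n-i}$; cf.\ \cite[\S2.4]{Lu24}. Our additional axiom is:
\begin{itemize}
\item[LM9.] (Clifford) \eqref{cliff} holds for all $\kappa\in I$.
\end{itemize}
We identify the Clifford algebra with $\bw\Lambda_{\kappa,R}$ so that left multiplication by a vector $v$ is $v\wedge{}+\iota_v$, where $\iota_v$ is contraction with $(v,\cdot)$. Since $\CF_\kappa$ is isotropic, $f_1\cdots f_n=f_1\wedge\dots\wedge f_n$. Thus LM9 is linear in the Pl\"ucker coordinates. It holds on the generic fiber, because $V_{-\pi}$ is isotropic and its subspace $V_{-\pi}\cap\CF_\kappa$ of codimension $s$ kills $f_1\cdots f_n$. Hence it holds on $M_I^\loc$.

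\subsection{The local model}
The local model $M_I^\loc$ is the closure in $M_I^\naive$ of the generic fiber, which is the Grassmannian of $s$-planes in $V_\pi$. A closed subscheme lying between $M_I^\loc$ and $M_I^\naive$ is flat if and only if it equals $M_I^\loc$. By Nakayama's lemma, this can be tested on special fibers. We use two known results.

\begin{theorem}\label{known}
Assume that $m\in I$ if $n$ is even and $m-1\in I$.
\begin{enumerate}
\item[(i)] {\upshape\cite{Sm11,Sm14}} $M_I^\spin$ and $M_I^\loc$ have the same underlying space.
\item[(ii)] {\upshape\cite{PR08,Zh,PZ}} $M_{I,k}^\loc$ is reduced.
\end{enumerate}
\end{theorem}

Let $P_s\subset N_s$ be the span of the lines $\bw^n\CF$ for $\CF$ in the generic fiber.

\begin{proposition}\label{linear}
For every $I$, the special fiber $M_{I,k}^\loc$ is the closed subscheme of $M_{I,k}^\naive$ on which $\bw^n\CF_\kappa\subset P_s(\Lambda_\kappa)\otimes R$ for all $\kappa\in I$.
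\end{proposition}

\subsection{Orthogonal sums}\label{s:sum}
For an orthogonal sum of two lattice chains, direct sum defines a morphism
\[
M^\naive(r_1,s_1)\times M^\naive(r_2,s_2)\to M^\naive(r_1+r_2,s_1+s_2).
\]
It respects local models, since a product of flat schemes is flat. The wedge product maps $W_\eta\otimes W_{\eta'}$ into $W_{\eta\eta'}$, and it respects the spaces $W^{r,s}$ and $P_s$.

In particular, insert a hyperbolic plane $Fe_+\oplus Fe_-$ into $F^n$ so that $e_+$ becomes the $(m+1)$-st basis vector. For $0\le\kappa\le m+1$, the new standard lattice $\Lambda_\kappa^+$ is the sum of $\Lambda_{\min(\kappa,m)}$ and a lattice in this plane. To a point $x=(\CF_i)$ of signature $(r,s)$ we attach the point $x^+$ of signature $(r+1,s+1)$ obtained by adding $(Fe_+\cap\Lambda_i^+)_R$.

\begin{lemma}\label{stab}
The map $x\mapsto x^+$ preserves {\upshape LM6--LM8}. For a single index $\kappa$, it makes $M^\loc(r,s)$ a retract of an open subscheme of $M^\loc(r+1,s+1)$, and $x$ lies in the local model if and only if $x^+$ does.
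\end{lemma}
\begin{proof}
The first claim follows from the above, as $\Pi\pm\pi$ have rank one on the added summand. Let $\mathbb G_m$ act on $e_\pm$ with weights $\pm1$ and trivially on $F^n$. The top weight space of $W(\Lambda^+)$ is a copy of $W(\Lambda)$; let $\varpi$ be the projection onto it. If $y$ is a point of the generic fiber with $\varpi(y)\neq0$, then $\varpi(y)$ is a limit of translates of $y$. It is therefore of the form $x^+$, with $x$ in the generic fiber of signature $(r,s)$. By flatness, $\varpi$ maps the open subscheme $\{\varpi\ne0\}$ of $M^\loc(r+1,s+1)$ to $M^\loc(r,s)$. It sends $x^+$ to $x$.
\end{proof}

\section{Defining equations at a vertex lattice}\label{s:eq}
In this section and the next we fix $\kappa\in\{0,\dots,m\}$ and put
\[
\Lambda=\Lambda_\kappa,\qquad b=n-2\kappa,\qquad\nu=r-s\ge0 .
\]

\subsection{An auxiliary group}
Write $\hat e_j=\pi^{-1}e_j$, so that $\hat e_1,\dots,\hat e_\kappa,e_{\kappa+1},\dots,e_n$ is an $\CO_F$-basis of $\Lambda$. Let $B\subset\Lambda_\CO$ be the span of $e_{\kappa+1},\dots,e_{n-\kappa}$, let $A$ be the span of the other $2\kappa$ basis vectors, and let $C=A\oplus B$. For $v\in C$ put $v'=(\Pi-\pi)v$. Then $\Lambda_\CO=C\oplus C'$ and $C'_F=V_{-\pi}$. The form $\Psi(v_1,v_2)=\langle v_1,v_2'\rangle$ on $C$ satisfies
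\begin{equation}\label{psi}
\Psi=\pi^{-1}J\oplus H,\qquad(v_1,v_2')=-\pi\Psi(v_1,v_2),
\end{equation}
where $J$ is a unimodular alternating form on $A$ and $H$ is a unimodular symmetric form on $B$. Let $D=D_A+D_B$ be the operator $v\mapsto v'$, $v'\mapsto0$, extended as a derivation to
\[
\CE=\bw\Lambda_\CO=\bw(A\oplus A')\otimes\bw(B\oplus B').
\]

The group $\mathsf G=\Sp_4\times\SL_2\times\SL_2$ acts on $\CE$ over $\CO$ as follows; cf.\ \cite{Ho}. Let $\St$ be the standard representation of $\Sp_4$. The first factor of $\CE$ is the spin module of the quadratic space $A\otimes\St$. Using a Lagrangian of $A$ to form this spin module, one sees that it is $(\bw\St)^{\otimes\kappa}$ as an $\Sp_4$-module. An orthogonal basis of $B$ writes the second factor as a tensor product of $b$ modules $\langle1,v\wedge v'\rangle\oplus\langle v,v'\rangle$, whose summands are the standard representations of the two copies of $\SL_2$. In terms of degrees in $A,A',B,B'$, the weights are
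\[
\ep_1=\kappa-\deg_A,\quad\ep_2=\deg_{A'}-\kappa,\quad h_1=\deg_B+\deg_{B'}-b,\quad h_2=\deg_{B'}-\deg_B .
\]
Up to signs, the following root subgroups are the exponentials of the indicated operators:
\[
\begin{array}{ll@{\qquad}ll}
x_{2\ep_1}:&\text{contraction with }J\in\bw^2A^*,&x_{\ep_1+\ep_2}:&D_A,\\
x_{2\ep_2}:&\text{product with }J^{-1}\in\bw^2A',&x_{\ep_2-\ep_1}:&\text{product with }J^{-1}\in A\otimes A',\\
x_1:&\text{product with }H^{-1}\in B\otimes B',&x_2:&D_B.
\end{array}
\]

Let $\mathsf S\cong\SL_2$ be the Lefschetz group of the alternating form which pairs $C$ with $C'$ by $J\oplus H$ and vanishes on each. It lies diagonally in the product of the first $\SL_2$ and the $\SL_2\subset\Sp_4$ with roots $\pm(\ep_1-\ep_2)$. Its Weyl element $\sigma$ is the star operator of that form. It exchanges $\ep_1$ and $\ep_2$, anticommutes with $D_A$ and commutes with $D_B$.

\subsection{The generic fiber}
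Let $\delta$ be the automorphism of $V$ which multiplies $A$ by $\pi$ and fixes $A',B,B'$. Then $\gamma=\exp(D/2\pi)\,\delta$ maps $C_F$ to $V_\pi$, fixes $C'$, and pulls $\langle\,,\rangle$ back to the form defining $\mathsf S$. So $W^{r,s}=\gamma(\CE_s)$, where $\CE_s=\bw^sC_F\otimes\bw^rC'_F$. The duality between $V_\pi$ and $V_{-\pi}$ also identifies $W^{r,s}$ with $\bw^sV_\pi\otimes\bw^sV_\pi$, up to a scalar.

\begin{lemma}\label{generic}
The spaces $N_s$ and $N_s^-$ consist of the symmetric and the antisymmetric tensors respectively, and $P_s$ is the Cartan square of $\bw^sV_\pi$. Moreover $N_s=\gamma(\CE_s^\sigma)$ and $P_s=\gamma(\CE_s^{\mathsf S})$.
\end{lemma}
\begin{proof}
For $s$-planes $U_1,U_2\subset V_\pi$, the subspace $U_1\oplus U_2^\perp\subset V_\pi\oplus V_{-\pi}$ has Pl\"ucker line $\bw^sU_1\otimes\bw^sU_2$. Its orthogonal complement for either form is $U_2\oplus U_1^\perp$. The generic fiber is the locus $U_1=U_2$, so $P_s$ is the Cartan square. This is $\gamma(\CE_s^{\mathsf S})$ by skew $(\mathrm{GL}_n,\mathrm{GL}_2)$-duality \cite{Ho}. The operators $*$, $\gamma\sigma\gamma^{-1}$ and the exchange of tensor factors act in the same way on the above lines. These lines form an irreducible variety spanning $W^{r,s}$, so the three operators are proportional. Evaluating them on $P_s$ finishes the proof.
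\end{proof}

\subsection{Naive, wedge and Clifford conditions}
The \emph{weights} of a vector are the weights of its nonzero components. By \eqref{psi}, modulo $\pi$ we have $\iota_{v'}=0$ for $v\in B$, while for $v\in A$ the operator $\iota_{v'}$ is contraction with $J(v,\cdot)$. Hence there is an element $\theta\ne1$ of the root group of $\ep_1-\ep_2$ such that
\begin{equation}\label{theta}
v'\wedge{}+\iota_{v'}=\theta^{-1}\circ(v'\wedge{})\circ\theta\quad\text{on }\CE_k,\qquad v\in C.
\end{equation}
We consider the following conditions on a vector $w$ of a $\mathsf G_k$-module.
\begin{itemize}
\item[(N)] The weights of $w$ satisfy $\ep_2-\ep_1+h_1=0$, and $w$ is fixed by the groups $x_{2\ep_1}(t)$, $x_{2\ep_2}(t)x_1(t)$ and $x_{\ep_1+\ep_2}(t)x_2(t)$.
\item[(W$_\nu$)] The weights of $w$ satisfy $\ep_1+\ep_2+h_2\ge\nu$.
\item[(C$_\nu$)] The weights of $\theta w$ satisfy $2\ep_2+h_1+h_2\ge\nu$.
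\end{itemize}

\begin{lemma}\label{naive}
The signs above can be chosen so that the following holds. Let $R$ be a $k$-algebra, let $\CF\in M^\naive_{\{\kappa\}}(R)$, and let $w\in\bw^n\CF$. Then $w$ satisfies {\upshape(N)}. If $\nu>0$, then {\upshape LM6} implies {\upshape(W$_\nu$)}. Finally, {\upshape LM9} implies {\upshape(C$_\nu$)}. All three conditions hold on $\ov P_s$.
\end{lemma}
\begin{proof}
The weight condition in (N) says that $w$ has degree $n$. By LM2--LM4, the form $\pi_0\langle\,,\rangle$ vanishes on $\CF$, and the bivector $\omega\in\bw^2\Lambda_\CO$ inverse to $\langle\,,\rangle$ maps to zero in $\bw^2(\Lambda_R/\CF)$. So $w$ is fixed by the exponentials of contraction with the former and of product with the latter. Modulo $\pi$, the form is $\pm J$ on $A$, and $\omega$ is $\pm J^{-1}\pm H^{-1}\in\bw^2A'\oplus B\otimes B'$. This gives the first two groups. By LM5, $1+t\Pi$ acts on $w$ by $(1+t\pi)^s(1-t\pi)^r$. Since $\Pi\equiv D$ modulo $\pi$, this gives the third.

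Axiom LM6 implies that the minors of size $s+1$ of $\CF\to C_R$ vanish. Then $\deg_C\le s$ on all components of $w$, which is (W$_\nu$). By \eqref{theta}, LM9 says that $\bw^{s+1}C'\wedge\theta w=0$. So $\deg_{C'}\ge r$ on all components of $\theta w$, which is (C$_\nu$). Each of these conditions is the reduction of $\CO$-linear equations valid on the generic fiber, so it holds on $\ov P_s$.
\end{proof}

\subsection{Spin condition}
\begin{lemma}\label{spin}
The weights of every vector in $\ov W_{\pm1}$ satisfy $h_1+h_2\ge0$. The intersection $\ov W_1\cap\ov W_{-1}$ is the sum of the weight spaces of $\ov W$ with $h_1+h_2>0$.
\end{lemma}
\begin{proof}
The decomposition $\Lambda_\CO=(A\oplus\Pi A)\oplus B\oplus\Pi B$ is orthogonal for $(\,,)$, and dividing the last summand by $\pi$ gives a unimodular lattice. If $W^j\subset W(\Lambda)$ is the part of degree $j$ in $\Pi B$, it follows that $*W^j=\pi^{2j-b}W^{b-j}$. So $W_{\pm1}(\Lambda)$ is the direct sum of the modules $(1\pm*)W^j$ for $j>b/2$ and of the corresponding eigenlattice in $W^{b/2}$. Now reduce modulo $\pi$ and note that $h_1+h_2=2\deg_{B'}-b$.
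\end{proof}

\subsection{Strengthened spin condition}
\begin{lemma}\label{ss}
Let $w\in\ov N_s$ and $j\ge0$. Let $u_c(t)$ be the component of $\exp(tD_A)w$ on which $\ep_1+\ep_2+h_2=\nu+2j$ and $\ep_2-\ep_1=c$.
\begin{enumerate}
\item[(i)] We have $\deg_t(1+\sigma)u_0\le j/2$ and $\deg_t(1-\sigma)u_0\le(j-1)/2$.
\item[(ii)] If $j=1$, then $\sigma u_1=-du_{-1}/dt$. If $j=2$, then $u_1$ is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Lift $w$ to $\gamma\tilde w\in N_s(\Lambda)$, with $\tilde w\in\CE_s^\sigma$, and define the $u_c$ for the lift. They are integral polynomials of degree at most $j$, and they are components of
\[
\exp\bigl((t+\tfrac1{2\pi})D_A+\tfrac1{2\pi}D_B\bigr)\,\delta\tilde w .
\]
The operator $\delta\sigma\delta^{-1}$ fixes $\delta\tilde w$, anticommutes with $D_A$ and commutes with $D_B$. It equals $\pi^{-c}\sigma$ where $\ep_2-\ep_1=c$. Therefore
\[
\sigma u_c(t)=\pi^c\,u_{-c}(-t-\pi^{-1}).
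\]
A coordinate $h\in\CO[t]$ of $(1\pm\sigma)u_0$ thus satisfies $h(-t-\pi^{-1})=\pm h(t)$. If its reduction is nonzero, the degree of the reduction is the number of integral roots of $h$. Each such root has a non-integral mirror image, and for the minus sign $-1/(2\pi)$ is a further root. This proves (i).

For (ii), write $u_{-1}=v_0+v_1t+v_2t^2$, where $v_2=0$ if $j=1$. Then
\[
\sigma u_1=(\pi v_0-v_1+\pi^{-1}v_2)+(2v_2-\pi v_1)t+\pi v_2t^2 .
\]
Integrality forces $v_2\equiv0$ modulo $\pi$, and both claims follow.
\end{proof}

\section{Flatness}\label{s:flat}

\subsection{Reduction to binary forms}
Write $\nabla(\cdot)$ for induced (dual Weyl) modules. As $p\ne2$, the module $\bw\St_k$ is a direct sum of induced modules of dimensions $1$, $4$ and $5$. Tensor products of induced modules have good filtrations \cite[II.4.21]{Ja}. So $\CE_k$ has a filtration by $\mathsf G_k$-submodules with factors
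\[
\nabla=\nabla(\mu_1,\mu_2)\otimes\nabla(l)\otimes\nabla(q),\qquad\kappa\ge\mu_1\ge\mu_2\ge0,\quad l+q\equiv n\pmod2 .
\]
Conditions (N), (W$_\nu$), (C$_\nu$), the inequalities of Lemma \ref{spin} and the relations of Lemma \ref{ss} involve only the action of $\mathsf G_k$. If they hold on a subspace of $\CE_k$, they hold on its graded pieces, which are subspaces of the factors $\nabla$. We may therefore bound dimensions one factor at a time.

Put $d=\mu_1-\mu_2$. Call a factor \emph{relevant} if $l\equiv d\pmod2$ and $l\le\mu_1+\mu_2$. In that case put
\[
\alpha=\max\Bigl(0,\frac{l-d}2\Bigr),\quad a=\mu_2-\alpha\ge0,\quad d'=\min(d,l),\quad j_0=\frac{\mu_1+\mu_2+q-\nu}2 .
\]
For $\varphi\in k[x,y]$, let $\deg_*\varphi$ be the degree in $t$ of $\varphi(x+t,y+t)$.

\begin{lemma}\label{poly}
If $\nabla$ is not relevant, then {\upshape(N)} has no nonzero solution in $\nabla$. If it is relevant, there is an injective linear map $w\mapsto\varphi\in k[x,y]$ on the solutions of {\upshape(N)} with the following properties.
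\begin{enumerate}
\item[(i)] $\deg_x\varphi\le d'$, $\deg_y\varphi\le q$ and $\deg_*\varphi\le a$.
\item[(ii)] If the weights of $w$ satisfy $h_1+h_2\ge0$, then $2\deg\varphi\le d'+q$. The same holds with strict inequalities.
\item[(iii)] Under {\upshape(W$_\nu$)}, $\deg\varphi\le j_0-\alpha$.
\item[(iv)] Under {\upshape(C$_\nu$)}, the part $\varphi_g$ of degree $g$ has $\deg_*\varphi_g\le a-g+(d'+q-\nu)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\pr$ be the projection onto the weights with $\ep_1+\ep_2=\mu_1+\mu_2$. Its image is $\nabla(d)\otimes\nabla(l)\otimes\nabla(q)$. We realize this as the polynomials of degrees at most $d,l,q$ in $z,x,y$, on which $\theta$, $x_1(t)$, $x_2(t)$ act by the translations $z+1$, $x+t$, $y+t$. The monomial $z^ex^iy^j$ has weight $(\mu_1-e,\mu_2+e;l-2i,q-2j)$.

Put $\Phi=\pr(w)$. For $\upsilon=x_{2\ep_1}(t_0)x_{2\ep_2}(t_1)x_{\ep_1+\ep_2}(t_2)$, condition (N) gives
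\begin{equation}\label{transl}
\pr(\upsilon w)=\Phi(z,x-t_1,y-t_2).
\end{equation}
These $\upsilon$ form the unipotent radical of the Siegel parabolic. The module $\nabla(\mu_1,\mu_2)$ is induced from the opposite parabolic, with evaluation map $\pr$. Since the big cell is dense, \eqref{transl} shows that $\Phi$ determines $w$.

By (N), the monomials of $\Phi$ have $e=i-(l-d)/2$. So $\Phi=0$ unless $l\equiv d\pmod2$. In that case $\Phi$ is determined by $f=\Phi(1,x,y)$, and $f=x^\alpha\varphi$ with $\deg_x\varphi\le d'$ and $\deg_y\varphi\le q$. Since $l-2\alpha=d'$, we get (ii). The terms of top degree in $t_1,t_2$ in \eqref{transl} show that $w$ has a weight with $\ep_1+\ep_2=\mu_1+\mu_2-2\deg f$. Since $h_2\le q$, we get (iii).

The element $\theta^{-1}x_{2\ep_2}(t)\theta$ is of the form $\upsilon$, with $t_1=t$ and $t_2$ a nonzero multiple of $t$. After rescaling $y$ we obtain
\[
\pr\bigl(x_{2\ep_2}(t)\,\theta w\bigr)\big|_{z=0}=f(x-t,y-t).
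\]
Suppose $\varphi_g\ne0$, and put $j=\alpha+\deg_*\varphi_g$. The coefficient of $t^j$ shows that $\theta w$ has a weight with
\[
(\ep_1,\ep_2)=(\mu_1,\mu_2-2j),\qquad h_1+h_2=l+q-2(g+\alpha-j).
\]
Such a weight occurs in $\nabla$ only if $j\le\mu_2$. This proves (i), and it shows that $\varphi=0$ if $l>\mu_1+\mu_2$. Inserting the same weight into (C$_\nu$) gives (iv).
\end{proof}

\subsection{The dimension count}
For a relevant factor, let $\CT=\{d'+q,\ d'+q-2,\dots,|d'-q|\}$. All $\tau\in\CT$ have the parity of $\nu$. For any integer $a_0$, the forms of degree $g$ with $\deg_x\le d'$, $\deg_y\le q$ and $\deg_*\le a_0$ make up a space of dimension
\begin{equation}\label{forms}
\#\bigl\{(\tau,i):\tau\in\CT,\ 0\le i\le\min(a_0,\tau),\ \tau-2i=d'+q-2g\bigr\}.
\end{equation}
Indeed, the three conditions ask for divisibility by powers of the coprime forms $y$, $x$ and $x-y$, so the dimension does not depend on the characteristic. In characteristic zero the space is the kernel of $(\partial_x+\partial_y)^{a_0+1}$ on a weight space of $\nabla(d')\otimes\nabla(q)=\bigoplus_{\tau\in\CT}\nabla(\tau)$, which gives \eqref{forms}.

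We count triples $(\nabla,\tau,i)$, with $\nabla$ a relevant factor, $\tau\in\CT$ and $0\le i\le a$, in three ways:
\begin{align*}
\rho(\nu)&=\#\{\,-\tau\le\nu-2a+4i\le\tau\,\},\\
\beta(\nu)&=\#\{\,\nu-2a+4i\le\tau,\ 2i\le\tau\,\},\\
\beta^\circ(\nu)&=\#\{\,\nu-2a+4i\le\tau,\ 2i<\tau\,\}.
\end{align*}
In the notation of \eqref{forms}, parts (ii) and (iv) of Lemma \ref{poly} read $2i\le\tau$ and $\nu-2a+4i\le\tau$. This gives the following bound.

\begin{corollary}\label{bound}
A subspace of $\CE_k$ on which {\upshape(N)}, {\upshape(C$_\nu$)} and $h_1+h_2\ge0$ hold has dimension at most $\beta(\nu)$. If $h_1+h_2>0$ on it, its dimension is at most $\beta^\circ(\nu)$. Condition {\upshape(C$_\nu$)} can be dropped from the first assertion if $\nu\le1$, and from the second if $\nu=2$.
\end{corollary}
\begin{proof}
In the last two cases the parity of $\tau$ gives $2i\le\tau-\nu$. Together with $i\le a$, this already implies $\nu-2a+4i\le\tau$.
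\end{proof}

\begin{lemma}\label{count}
We have $\dim P_s=\rho(\nu)$ and $\beta(\nu)+\beta^\circ(\nu+2)=\rho(\nu)+\rho(\nu+2)$.
\end{lemma}
\begin{proof}
By Lemma \ref{generic}, $\dim P_s$ is the dimension of the part of $\CE_F^{\mathsf S}$ with $\ep_1+\ep_2+h_2=\nu$. It can be computed from the characters of the factors $\nabla$. Put $\{j\}_z=z^j-z^{-j}$, $j_-=d+1$ and $j_+=\mu_1+\mu_2+3$. Write the character of $\nabla(\mu_1,\mu_2)$ at $(z\zeta,z/\zeta)$ as $\sum_{j>0}Q_j(z)\{j\}_\zeta/(\{1\}_z\{1\}_\zeta)$. Weyl's formula says that
\[
(z^2+z^{-2}-\zeta^2-\zeta^{-2})\sum_jQ_j(z)\{j\}_\zeta=\{j_+\}_z\{j_-\}_\zeta-\{j_-\}_z\{j_+\}_\zeta .
\]
Comparing coefficients, one finds
\[
Q_j=\{\min(j,j_-)\}_z\,\{j_+-\max(j,j_-)\}_z/\{2\}_z
\]
for $j<j_+$ with $j\equiv j_-\pmod2$, and $Q_j=0$ otherwise. Take $j=l+1$. Then only relevant factors contribute $\mathsf S$-invariants, and the contribution of each has character
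\[
\frac{\{2a+2\}_z}{\{2\}_z}\cdot\frac{\{d'+1\}_z}{\{1\}_z}\cdot\frac{\{q+1\}_z}{\{1\}_z}
=\sum_{i=0}^az^{2a-4i}\sum_{\tau\in\CT}\frac{\{\tau+1\}_z}{\{1\}_z}.
\]
The coefficient of $z^\nu$ gives the first formula.

We prove the second for fixed $\nabla$ and $\tau$. Suppose $\nu-2a\ge-\tau$. Then the lower bounds in $\rho(\nu)$ and $\rho(\nu+2)$ are automatic, and so are the bounds on $2i$ in $\beta(\nu)$ and $\beta^\circ(\nu+2)$. Otherwise $\nu+2-2a\le-\tau$, and in particular $2a>\tau$. The right side then counts all of $-\tau,-\tau+2,\dots,\tau$. The left side is $\#\{i\ge0:2i\le\tau\}+\#\{i\ge0:2i<\tau\}$. Both equal $\tau+1$.
\end{proof}

\subsection{The Clifford condition}
\begin{proof}[Proof of Theorem \ref{main2}]
Let $Y\subset\ov W_{(-1)^s}$ be defined by (N) and (C$_\nu$). It contains $\ov P_s$. By Lemma \ref{naive} and Proposition \ref{linear}, it suffices to show that $Y=\ov P_s$ for every $\kappa$.

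The space $\ov P_{s-1}$, which we take to be zero if $s=0$, lies in $\ov W_{(-1)^{s-1}}$ and satisfies (N) and (C$_{\nu+2}$). By Lemma \ref{spin}, we can apply Corollary \ref{bound} to its sum and to its intersection with $Y$:
\[
\dim Y+\rho(\nu+2)=\dim(Y+\ov P_{s-1})+\dim(Y\cap\ov P_{s-1})\le\beta(\nu)+\beta^\circ(\nu+2).
\]
Lemma \ref{count} now gives $\dim Y\le\rho(\nu)=\dim\ov P_s$.
\end{proof}

\subsection{The flat cases of Theorem \ref{main}}
If $s\le1$, then $N_s=P_s$ by Lemma \ref{generic}, so case (i) follows from Proposition \ref{linear}. The next two propositions give cases (ii) and (iii).

\begin{proposition}\label{balanced}
If $\nu\le2$, then {\upshape LM1--LM5} and {\upshape LM7} define $M_I^\loc$.
\end{proposition}
\begin{proof}
Let $Y\subset\ov W_{(-1)^s}$ be defined by (N) alone. If $\nu\le1$, the preceding proof applies unchanged, by the last sentence of Corollary \ref{bound}. If $\nu=2$, we use $\ov P_{s+1}$ in place of $\ov P_{s-1}$ and obtain $\dim Y+\rho(0)\le\beta(0)+\beta^\circ(2)$. In both cases $Y=\ov P_s$.
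\end{proof}

\begin{proposition}\label{small}
If $\nu\ge3$ and $I\subset\{0,1,2\}$, then $M_I=M_I^\loc$.
\end{proposition}
\begin{proof}
Let $\kappa\le2$, and let $Y\subset\ov N_s$ be defined by (N) and (W$_\nu$). As before, it suffices to show that the graded piece of $Y$ in each relevant factor has dimension at most the contribution of that factor to $\rho(\nu)$. We have $\nu-2a\ge-1$, and hence $\nu-2a\ge-\tau$ by parity. So this contribution is
\begin{equation}\label{target}
\#\{(\tau,i):\tau\in\CT,\ 0\le i\le a,\ 4i\le2a+\tau-\nu\}.
\end{equation}
By Lemma \ref{poly}(iii) we may assume $j_0\ge0$.

\smallskip\noindent\textbf{Case 1:} $l=\mu_1+\mu_2$. Here $a=0$, and Lemma \ref{poly}(iii) says that $d'+q-2\deg\varphi\ge\nu$. By \eqref{forms} the dimension is at most $\#\{\tau\in\CT:\tau\ge\nu\}$, which is \eqref{target}.

\smallskip
In the remaining cases $l\le\mu_1+\mu_2-2$, so $d+l\le2\mu_1-2\le2$. We apply Lemma \ref{ss} with $j=j_0$. By \eqref{transl}, $\sum_cu_c(t)=\Phi(z,x,t)$ up to rescaling $t$, and the terms in $x^i$ have $c=2i-l$.

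\smallskip\noindent\textbf{Case 2:} $(d,l)=(0,0)$, $(2,0)$ or $(0,2)$. Here $\CT=\{q\}$ and $\Phi=z^{d/2}x^{l/2}\varphi(y)$ with $\deg\varphi\le a$. The Weyl element $\sigma$ acts on $\Phi$ by $(-1)^{(d+l)/2}$. So Lemma \ref{ss}(i) gives
\[
4\deg\varphi\le2j_0-d-l=2a+q-\nu ,
\]
and the dimension is at most \eqref{target}.

\smallskip\noindent\textbf{Case 3:} $d=l=1$, so that $(\mu_1,\mu_2)=(2,1)$. Here $a=d'=1$ and $q\ge2j_0$, and \eqref{target} equals $\min(j_0+1,4)$. By Lemma \ref{poly}, $\varphi$ lies in the span of $1,x,y,y(x-y)$ and has degree at most $j_0$. This suffices unless $j_0\in\{1,2\}$. Lemma \ref{ss}(ii) excludes $\varphi=x$ if $j_0=1$, and it excludes $\varphi=y(x-y)$ if $j_0=2$. In both cases the bound drops by one, as required.
\end{proof}

\begin{remark}\label{pappas}
For $\kappa=0$ only Case 1 occurs. That case works for every $\nu\ge0$ and uses only (N) and (W$_\nu$), the latter being unnecessary for $\nu=0$. Hence $M^\wedge_{\{0\}}$ is flat for all signatures and all odd $p$, which removes the hypotheses $r>s$ and $p\ge2s-1$ from the flatness theorem of \cite{Lu26}.
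\end{remark}

\section{Failure of flatness}\label{s:fail}
Like Smithling's counterexample for the spin model \cite{Sm15}, ours is an infinitesimal deformation of the \emph{worst point} $\CF_i=\Pi\Lambda_{i,k}$, which is the special fiber of $M^\loc(n,0)$. We take the sum of two first order deformations, and use that a product of two antisymmetric tensors is symmetric. In this section all points are defined on the full lattice chain.

Let $w^0$ generate $\bw^nC'$. For $X\in\mathrm{End}(C)$, let $w(X)$ be the term linear in $X$ of the Pl\"ucker vector of the graph $\{v'+Xv\}$.

\subsection{A first order deformation}
Let $n\in\{3,4\}$ and $R=k[\varepsilon]/(\varepsilon^2)$. Define an endomorphism $T$ of $F^n$ by
\[
Te_1=-\pi e_{n-1},\qquad Te_2=\pi e_n,\qquad Te_j=0\quad(j>2).
\]
It is nilpotent and self-adjoint, and it preserves every $\Lambda_i$. Put $\CF_i=(\Pi+\varepsilon T)\Lambda_{i,R}$. This is the graph of $\varepsilon X$, where $X$ is induced by $T$ on $\Lambda_i/\pi\Lambda_i$, and $\Pi$ acts on it by $\varepsilon X$. Since $(-\Pi+\varepsilon T)(\Pi+\varepsilon T)=0$, the family is self-dual. So it is a point $\xi$ of the naive model, with Pl\"ucker vector $w=w^0+\varepsilon w(X)$ at the index $\kappa$.

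\begin{lemma}\label{block}
\begin{enumerate}
\item[(i)] The point $\xi$ lies in $M^\loc(n-2,2)$.
\item[(ii)] For every $\kappa$, we have $w(X)\in\ov{N_1^-}$.
\item[(iii)] In the Clifford algebra, $\hat e_1'\cdot w$ is a nonzero multiple of $\varepsilon$ if $\kappa\ge1$, and so is $\hat e_1'\hat e_2'\cdot w$ if $\kappa=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Conjugation on $\CO$ shows that $M^\loc_k(1,2)=M^\loc_k(2,1)$. So by Proposition \ref{balanced} we need only check LM7. If $b>0$, then $X$ kills $B$, so $\deg_{B'}=b$ on $w$ and Lemma \ref{spin} gives LM7 for both signs. If $b=0$, then $\Lambda$ is unimodular for $(\,,)$, and $\CF_\kappa$ lies in the same component of the orthogonal Grassmannian as $C'$. This component is smooth over $\CO$, so $w\in\ov W_1\otimes R$.

(ii) The operator $X$ is the reduction of the traceless endomorphism
\[
\tilde X=\pi\bigl(\Psi(e_n,\cdot)\,e_{n-1}-\Psi(e_{n-1},\cdot)\,e_n\bigr)\in\mathrm{End}(C).
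\]
The map $v_1\otimes v_2\mapsto\exp(D/2\pi)\,w(\Psi(v_2,\cdot)v_1)$ is, up to a scalar, the identification of $W^{n-1,1}$ with a tensor square used in Lemma \ref{generic}. So $\exp(D/2\pi)w(\tilde X)\in N_1^-$. This vector equals $w(\tilde X)$, because $Dw(\tilde X)=\mathrm{tr}(\tilde X)w^0=0$.

(iii) Both products vanish modulo $\varepsilon$. The part of degree $n+1$ of $\hat e_1'\cdot w$ is $\pm\varepsilon\,e_{n-1}\wedge w^0$. The part of degree $n$ of $\hat e_1'\hat e_2'\cdot w$ is
\[
\varepsilon\bigl((\hat e_2',X\hat e_1)-(\hat e_1',X\hat e_2)\bigr)w^0=-2\varepsilon w^0.\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Assume $s\ge2$ and $r-s\ge3$. It suffices to find a point of $M_{\{0,\dots,m\}}$ whose component at each $\kappa\ge3$ lies outside $M^\loc_{\{\kappa\}}$.

First let $s=2$, so that $n\ge7$. Write $F^n$ as the orthogonal sum of the span of $e_1,e_2,e_{n-1},e_n$, the span of $e_3,e_4,e_{n-3},e_{n-2}$, and the span of the remaining basis vectors. The second summand has dimension $3$ if $n=7$ and dimension $4$ otherwise. Over $R=k[\varepsilon_1,\varepsilon_2]/(\varepsilon_1^2,\varepsilon_2^2)$, put
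\[
x=\xi(\varepsilon_1)\oplus\xi(\varepsilon_2)\oplus(\text{worst point}).
\]
The matrix of $\Pi|\CF_i$ has entries in the maximal ideal of $R$, whose cube is zero. So LM6 holds.

Modulo $\varepsilon_1$, and also modulo $\varepsilon_2$, the point $x$ lies in $M^\loc(n-2,2)$ by Lemma \ref{block}(i) and \S\ref{s:sum}. Hence at every $\kappa$ the coefficients of $1,\varepsilon_1,\varepsilon_2$ in its Pl\"ucker vector lie in $\ov N_2$. By Lemma \ref{block}(ii), the coefficient of $\varepsilon_1\varepsilon_2$ lies in
\[
\ov{N_1^-}\wedge\ov{N_1^-}\wedge\ov N_0\subset\ov N_2 .
\]
So $x$ satisfies LM7 and LM8.

On the other hand, let $\kappa\ge3$. By Lemma \ref{block}(iii), Clifford multiplication by $\hat e_1'\hat e_2'\hat e_3'$ sends the Pl\"ucker vector to a nonzero multiple of $\varepsilon_1\varepsilon_2$. So LM9 fails at $\kappa$.

For general $s$, start from this point in signature $(r-s+2,2)$ and apply $x\mapsto x^+$ a total of $s-2$ times. Every index $\kappa\ge3$ of the new chain comes from an index $\ge3$ of the original one, so Lemma \ref{stab} completes the proof.\qed

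\section{Consequences and applications}\label{s:app}
Let $\CL$ be a self-dual lattice chain in any $F/F_0$-hermitian space of dimension $n$. Let $I$ be the set of numbers $\frac12\mathrm{length}(\Lambda/\Lambda^\vee)$, where $\Lambda\in\CL$ satisfies $\Lambda^\vee\subset\Lambda\subset\pi^{-1}\Lambda^\vee$. All the axioms make sense for $\CL$, with LM9 imposed on these lattices. They are invariant under automorphisms of the polarized chain. They can therefore also be imposed on the Hodge filtration in the Rapoport--Zink integral model of a unitary similitude Shimura variety over $\mathbb Q$ whose level at $p$ is the stabilizer of $\CL$; cf.\ \cite[\S6]{Lu24}.

\begin{corollary}
Theorems \ref{main} and \ref{main2} hold for $\CL$. The integral model defined by {\upshape LM7} and {\upshape LM9} is flat over $\CO_F$. The one defined by {\upshape LM6--LM8} is flat in cases {\upshape(i)--(iii)} of Theorem \ref{main}.
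\end{corollary}
\begin{proof}
After an unramified extension, $\CL$ becomes the standard chain of type $I$. The assertions about integral models follow from the local model diagram \cite{RZ}.
\end{proof}

\section{Proof of Proposition \ref{linear}}\label{s:lin}

\subsection{Affine flag varieties}
Let $G=\mathrm{SU}_n$ be attached to $k((u))/k((u^2))$, and let $\lambda_i\subset k((u))^n$ be the standard lattices, with stabilizers $\CP_i\subset LG$. Let $\CX_I$ be the ind-scheme of self-dual lattice chains $(L_i)$ of type $I$ with $\det L_i=\det\lambda_i$. \'Etale locally, such a chain is $g\lambda_\bullet$ with $g$ unitary and $\det g\in R[[u]]^\times$. Up to sign, $\det g$ has the form $c/\bar c$ for a unit $c$, so it is the determinant of a diagonal unitary matrix fixing $\lambda_\bullet$. Hence $\CX_I$ is a disjoint union of one or two partial affine flag varieties of $G$. There is only one if $\max I<n/2$, since an element of determinant $-1$ then fixes the chain.

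As in \cite[\S3]{PR09}, $M^\naive_{I,k}$ is identified with the locus $u\lambda_i\subset L_i\subset u^{-1}\lambda_i$ in $\CX_I$; the condition on determinants is LM5. The subscheme $M^\loc_{I,k}$ is stable under the Iwahori subgroup.

By \cite[Theorems 0.2, 0.3 and \S9]{PR08}, each partial flag variety of $G$ is the inductive limit of its Schubert varieties, and these are normal and compatibly Frobenius split. For a Schubert variety $X\subset LG/\CP$ and a $\CP$-stable Schubert variety $Z\subset LG/\CP'$, put
\[
X\tw Z=\{(g\CP,gz):g\CP\in X,\ z\in Z\}\subset LG/\CP\times LG/\CP'.
\]
This twisted product is normal and is resolved by the Demazure variety of a concatenated word. Every word is a subword of a reduced word, so the splittings of Demazure varieties in \cite[\S9]{PR08} apply. They split $X\tw Z$ compatibly with all twisted products contained in it. We use the standard consequences \cite[\S1.2]{BK05}:
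\begin{itemize}
\item[(F1)] Intersections of unions of Schubert varieties are reduced.
\item[(F2)] A section of an ample line bundle on a union of Schubert varieties extends to any Schubert variety containing that union. The same holds for twisted products.
\end{itemize}

\subsection{Sections of the determinant bundle}
Let $\CX=\CX_{\{\kappa\}}$ and $b=n-2\kappa$. Each Schubert variety in $\CX$ lies in the Grassmannian of a large finite subquotient of $k((u))^n$. Let $\CL$ now denote the resulting Pl\"ucker line bundle.

\begin{lemma}\label{plucker}
Assume $p\nmid n$, $b\ge8$ and $b\not\equiv2\pmod4$. Then every section of $\CL$ on a Schubert variety $X\subset\CX$ is a linear form in the Pl\"ucker coordinates.
\end{lemma}
\begin{proof}
Give $k((u))^n$ the symmetric $k$-bilinear form which takes the coefficient of $u^{-2}$ in $\phi$. A lattice $L\in\CX$ is isotropic, with $uL^\perp\subset L$ and $\dim L^\perp/L=b$. The lattices in $\CY=LG/\CP_m$ are maximal isotropic. Those containing a given $L$ form a spinor variety of $L^\perp/L$. We compute in a quadratic space $(u^N\lambda_0)^\perp/u^N\lambda_0$, with $N$ large enough for the varieties at hand. Let $S$ be its spin module, and let $\CM$ be the line bundle on $\CY$ defined by the spinor embedding.

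\smallskip\noindent\textbf{Step 1.} \emph{Spinor coordinates span $H^0(Z,\CM)$ for every Schubert variety $Z\subset\CY$.}
The bundle $\CM$ has degree one on the Schubert curve. By \cite[\S9]{PR08}, $\CY$ is a Kac--Moody flag variety of type $A_{n-1}^{(2)}$, for a node whose complement has type $C_m$. By Mathieu's Borel--Weil theorem \cite{Ma88,Ma89}, $\varinjlim H^0(Z,\CM)^*$ is the reduction modulo $p$ of the basic representation. This reduction is irreducible when $p$ does not divide the determinant $n$ of the Cartan matrix of $A_{n-1}$ \cite[Introduction]{BK02}. The annihilator of the spinor coordinates is a proper subspace, stable under the projective action of $LG(k)$. So it is zero.

\smallskip\noindent\textbf{Step 2.} Let $\CS_L\subset S$ be the span of the pure spinors of the lattices $L_1\in\CY$ containing $L$. It is a spin or half-spin module of $L^\perp/L$, and it is self-dual because $b\not\equiv2\pmod4$. Put
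\[
\mathcal Z=\{(L,L_1,L_2)\in\CX\times\CY\times\CY:L\subset L_1\cap L_2\}.
\]
The direct image of $\CM\boxtimes\CM$ under $\mathcal Z\to\CX$ is $\CS^*\otimes\CS^*$. Clifford multiplication by $\det L$ identifies $S/LS$ with the subspace of $S$ killed by $L$, which is dual to it. This gives $\CL^{-1}\otimes\CS^*\cong\CS$. The trace therefore defines a map
\[
\CS^*\otimes\CS^*\cong\CL\otimes\mathrm{End}(\CS)\longrightarrow\CL .
\]
It is split surjective, as the rank of $\CS$ is a power of $2$. It sends a product of two spinor coordinates to a matrix coefficient of $\det L$ acting on $S$, which is a linear form in the Pl\"ucker coordinates.

\smallskip\noindent\textbf{Step 3.} Projecting to $L_1$, write $\mathcal Z=\CY\tw\widetilde Z$, where $\widetilde Z$ is a Schubert variety in $LG/(\CP_\kappa\cap\CP_m)$. Let $Z\subset\CY$ be the image of $\widetilde Z$. The direct image of $\CO_{\widetilde Z}$ is $\CO_Z$, because $Z$ is normal and some Schubert subvariety of $\widetilde Z$ maps birationally onto it. Choose Schubert varieties $X_1,X_2,Z'\subset\CY$ such that $X_1\tw\widetilde Z$ contains the preimage of $X$ and
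\[
X_1\tw Z\subset X_1\times X_2\subset X_1\tw Z'.
\]
Given $f\in H^0(X,\CL)$, extend it by (F2) over the image of $X_1\tw\widetilde Z$ in $\CX$. By Step 2 it lifts to a section of $\CM\boxtimes\CM$ on $X_1\tw\widetilde Z$. This section descends to $X_1\tw Z$, and by (F2) it extends to $X_1\times X_2$. By Step 1 it is a sum of products of spinor coordinates. Applying the trace map shows that $f$ is a linear form.
\end{proof}

\subsection{The case of one index}
Assume first the hypotheses of Lemma \ref{plucker}. By Theorem \ref{known}(ii), $\CA=M^\loc_{\{\kappa\},k}$ is a union of Schubert varieties. Choose a Schubert variety $X$ containing the scheme $M^\naive_{\{\kappa\},k}$.

We show that the ideal of $\CA$ in $X$ is generated by sections of $\CL$, following the argument of Ramanathan \cite{Ra}. Choose $Z$ with $X\times X\subset X\tw Z$. The diagonal of $X$ is itself a twisted product, and it meets $\CA\tw Z$ in the diagonal of $\CA$. Let $j\ge1$, and let $f\in H^0(X,\CL^{j+1})$ vanish on $\CA$. By (F2), there is a section of $\CL\boxtimes\CL^j$ on $X\tw Z$ which equals $f$ on the diagonal and vanishes on $\CA\tw Z$. Restricting it to $X\times X$, we see that $f$ lies in the image of
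\[
H^0(X,\mathcal I_\CA\otimes\CL)\otimes H^0(X,\CL^j),
\]
as claimed.

By Lemma \ref{plucker}, $\CA$ is therefore the intersection of $M^\naive_{\{\kappa\},k}$ with the linear span of $\CA$. This span is contained in $\ov P_s$. By the same lemma and (F2), its dimension is $h^0(\CA,\CL)$, which is at least $\dim P_s$ by semicontinuity. So the span is $\ov P_s$, and the proposition holds in this case.

In general, adding hyperbolic planes increases $n$ and $b$ in steps of two and leaves $\kappa$ unchanged. Since $p$ is odd, we can reach the hypotheses of Lemma \ref{plucker} in this way. The map $x\mapsto x^+$ preserves the linear condition in the proposition, so Lemma \ref{stab} gives the result for every $\kappa$. The retraction in that lemma also shows that $M^\loc_{\{\kappa\},k}$ is reduced for every $\kappa$.

\subsection{General index sets}
By the preceding case, the subscheme described in Proposition \ref{linear} is the intersection in $\CX_I$ of the preimages of the schemes $M^\loc_{\{\kappa\},k}$ for $\kappa\in I$. The projections $\CX_I\to\CX_{\{\kappa\}}$ are smooth, so each preimage is a reduced union of Schubert varieties. By (F1) the intersection is reduced. It contains $M^\loc_{I,k}$, and its $k$-points satisfy LM6 and LM7. They therefore lie in $M_I^\loc$ by Theorem \ref{known}(i). If $n$ is even, $m-1\in I$ and $m\notin I$, we apply that theorem to $I\cup\{m\}$, after choosing $\CF_m$ by means of the surjection $M^\loc_{\{m-1,m\}}\to M^\loc_{\{m-1\}}$.\qed

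\end{document}
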